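\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Boundary regularity for the two-dimensional harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a smooth compact Riemannian surface with boundary, let $N$ be a smooth closed submanifold of a Euclidean space and let $\varphi\colon\partial\Sigma\to N$ be smooth. We study the harmonic map flow
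\begin{equation}\label{HMF}
\left\{
\begin{aligned}
u_t&=\tau_g(u)&&\text{in }\Sigma\times(0,T),\\
u&=\varphi&&\text{on }\partial\Sigma\times(0,T),
\end{aligned}
\right.
\end{equation}
where $u$ takes values in $N$ and the tension field $\tau_g(u)$ is the component of $\Delta_gu$ tangent to $N$. Smooth solutions can become singular in finite time. The question is whether this can happen at a point of $\partial\Sigma$.

Hamilton \cite{Ham} proved that there are no singularities at all if $N$ has nonpositive curvature. For general targets, Struwe \cite{Str} (on closed surfaces) and Chang \cite{Chang} (for the Dirichlet problem) constructed a global solution which is smooth except at finitely many points of space-time, where energy concentrates. Singularities do occur: Chang, Ding and Ye \cite{CDY} found one at the center of a disc, and D\'avila, del Pino and Wei \cite{DPW} placed them at any finite set of interior points of a planar domain.

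Energy minimizing maps with smooth boundary data are smooth near the boundary, by the work of Schoen and Uhlenbeck \cite{SU}. For the flow, only partial results were known. By Lemaire's theorem \cite{Lem}, a harmonic disc with constant boundary values is constant, so no bubble can be defined on a half-plane. This leaves open the possibility that a harmonic sphere travels to $\partial\Sigma$ in finite time, its size remaining much smaller than its distance to the boundary. Accordingly, boundary singularities are allowed for in \cite{Chang}, in the partial regularity theory of Chen and Lin \cite{CL} and in the bubbling analysis of Huang and Wang \cite{HW}. They can be excluded under equivariant symmetry in the disc, see \cite[Proposition A.13]{Sam}. On the other hand, del Pino, Musso and Wei \cite{PMW} showed that bubbles of this kind do reach a Dirichlet boundary for the equation $v_t=\Delta v+v^{(d+1)/(d-3)}$ in dimension $d\ge7$. To our knowledge, the question for \eqref{HMF} has been open since \cite{Chang}. We answer it for all surfaces, targets and boundary data.

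\begin{theorem}\label{main}
Let $T<\infty$ and let $u\in C^\infty(\Sigma\times[0,T),N)$ solve \eqref{HMF}. Then there is a neighbourhood $U$ of $\partial\Sigma$ in $\Sigma$ such that $u$ extends smoothly to $U\times[0,T]$.
\end{theorem}

The same holds beyond the first singular time.

\begin{cor}\label{cor}
Let $u$ be the global Struwe--Chang solution of \eqref{HMF} with smooth initial datum. There is a neighbourhood $U$ of $\partial\Sigma$ such that $u$ is smooth in $U\times(0,\infty)$.
\end{cor}

\begin{remark}
By \cite{DPW}, the set $U$ must depend on the data. The Dirichlet condition matters too, since boundary singularities do form under a free boundary condition \cite{SWZ}. We make no claim about bubbling as $t\to\infty$.
\end{remark}

Theorem \ref{main} comes from a local statement. Identify $\R^2$ with $\mathbb C$, write $z=x+iy$, and set
$$
\HH=\{y>0\},\qquad \Omega=B_1\cap\HH,\qquad I=[-1,1],\qquad \Gamma=\partial B_1\cap\overline\HH .
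$$
We denote by $\tau=\tau(u)$ the tension field for the Euclidean metric.

\begin{theorem}\label{local}
Let $\lambda\in C^\infty(\overline\Omega)$ be positive, let $T<\infty$ and let $u\in C^\infty(\overline\Omega\times[0,T),N)$ satisfy
\begin{equation}\label{flow}
\lambda u_t=\tau(u)\quad\text{in }\Omega\times(0,T),\qquad u=\varphi(x)\quad\text{on }I\times(0,T).
\end{equation}
Assume that $\sup_{t<T}\int_\Omega|\nabla u|^2$ and $\int_0^T\!\int_\Omega|u_t|^2$ are finite, and that $u(t)$ converges in $C^1_{\rm loc}(\overline\Omega\setminus\{0\})$ as $t\to T$. Then
\begin{equation}\label{noconc}
\lim_{r\to0}\ \limsup_{t\to T}\int_{\Omega\cap B_r}|\nabla u(t)|^2=0 .
\end{equation}
\end{theorem}

Our starting point is the work of Dupaigne, Farina and Petitt \cite{DFP} on the Lane--Emden equation in half-spaces and cones. They use a Poho\v{z}aev identity from \cite{BVPV}, in which the energy is weighted by the height above the boundary and the boundary term has a sign. The identity is generated by a conformal vector field. They apply it to the smooth rescaled solutions rather than to their singular limit, and control the errors by the dissipation in a monotonicity formula.

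We follow this scheme, with holomorphic vector fields pointing into $\HH$. In our problem the blow-up limit at a boundary point is a constant map, which gives no contradiction, so the errors must be estimated before passing to the limit. We show that they are quadratic in $\|\tau\|_{L^2}$ and proportional to $R\log(1/R)$, where $R$ is the distance from the bubbles to the boundary. Since $\int_0\frac{dR}{R\log(1/R)}=\infty$, reaching the boundary would dissipate an infinite amount of energy.

The main estimate, Lemma \ref{good}, bounds the energy away from the bubbles by the gradient on the boundary. It rests on a version with tension of the classical formula for $\Delta\log|\partial u|$ (see \cite{SY}) and on the exponential integrability argument of Brezis and Merle \cite{BM}. Repulsion between interior bubbles was used earlier by Topping \cite{Top}, for a different purpose.

\section{Proof of Theorem \ref{local}}

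Fix $K_N\ge1$ such that the curvature tensor of $N$ satisfies $2|R^N(a,b)\xi|\le K_N(|a|^2+|b|^2)|\xi|$, and set $\eps=1/(2K_N)$. Let $\mu_t$ be the measure on $\R^2$ with density $|\nabla u(t)|^2\mathbf 1_\Omega$, and let $u_T=\lim_{t\to T}u(t)$. By Fatou's lemma, $\nabla u_T\in L^2(\Omega)$. The hypotheses are preserved when $u$ and $\lambda$ are replaced by $u(\sigma z,t)$ and $\sigma^2\lambda(\sigma z)$ with $0<\sigma<1$, so we may assume $\int_\Omega|\nabla u_T|^2<\eps/2$. Then
\begin{equation}\label{outside}
\text{for each $\sigma>0$,}\qquad \mu_t(\Omega\setminus B_\sigma)<\eps/2\quad\text{for all $t$ close to $T$.}
\end{equation}
Choose $\Lambda\ge1$ such that, for all $t<T$,
$$
\mu_t(\Omega)+\sup_\Gamma|\nabla u(t)|+\|\varphi\|_{C^3(I)}+\|\lambda\|_{C^1(\overline\Omega)}+\sup_\Omega\lambda^{-1}\le\Lambda ,
$$
and put
\begin{equation}\label{delta}
\delta(t)=\Lambda+2\|\tau(u(t))\|_{L^2(\Omega)},\qquad\text{so that}\qquad\int_0^T\delta^2\,dt<\infty .
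\end{equation}
Unless otherwise stated, positive constants $C,c$ depend only on $N$ and $\Lambda$.

\subsection{Estimates at a fixed time}

In this subsection $t$ is fixed and omitted. We write $f(x)=|\nabla u(x,0)|^2$ for $x\in I$ and $f=0$ on $\R\setminus I$. We also write $\partial=\partial_x-i\partial_y$ and $\bar\partial=\partial_x+i\partial_y$, without the usual factor $\frac12$. Vector fields are identified with functions $Z=Z_1+iZ_2$, and $\partial_Zu=Z_1u_x+Z_2u_y$.

\subsubsection{A Poho\v{z}aev-type inequality}

\begin{lemma}\label{poho}
For every Lipschitz vector field $Z$ on $\overline\Omega$,
\begin{equation}\label{P}
-\int_\Omega\tau\cdot\partial_Zu\ \ge\ \int_I\Big(Z_2\big(\tfrac12f-|\varphi'|^2\big)+Z_1\,\varphi'\cdot u_y\Big)dx-\frac12\int_\Omega|\bar\partial Z|\,|\nabla u|^2-\Lambda^2\int_\Gamma|Z| .
\end{equation}
In particular,
\begin{equation}\label{rellich}
\int_If\,dx\le C\delta .
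\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the symmetric tensor with $\mathcal T_{11}=-\mathcal T_{22}=\frac12(|u_x|^2-|u_y|^2)$ and $\mathcal T_{12}=u_x\cdot u_y$. Then $Z\cdot\dv\mathcal T=\Delta u\cdot\partial_Zu=\tau\cdot\partial_Zu$. Hence, with $\mathbf n$ the outer normal,
$$
-\int_\Omega\tau\cdot\partial_Zu=\int_\Omega\big(\mathcal T_{11}\re\bar\partial Z+\mathcal T_{12}\im\bar\partial Z\big)-\int_{\partial\Omega}\mathcal T(\mathbf n,Z).
$$
We have $\mathcal T_{11}^2+\mathcal T_{12}^2\le\frac14|\nabla u|^4$. On $I$, we have $u_x=\varphi'$ and $-\mathcal T(\mathbf n,Z)=\mathcal T_{12}Z_1+\mathcal T_{22}Z_2$. This proves \eqref{P}, and the choice $Z=i$ gives \eqref{rellich}.
\end{proof}

\subsubsection{Control of the energy by the boundary gradient}

\begin{lemma}\label{bochner}
Let $\ell=\log(1+|\nabla u|^2/\delta^2)$. There is a smooth vector field $V$ on $\overline\Omega$, with $|V|\le|\tau|/\delta$, such that
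$$
\Delta\ell\ge\dv V-q\quad\text{in }\Omega,\qquad\text{where }q=K_N|\nabla u|^2+|\tau|^2/\delta^2 .
$$
\end{lemma}

\begin{proof}
Equip $u^*TN\otimes\mathbb C$ with the pull-back connection and with the Hermitian product $\langle\cdot,\cdot\rangle$, linear in its first argument. Let $D=\nabla_x-i\nabla_y$, $\bar D=\nabla_x+i\nabla_y$ and $s=u_x-iu_y$. Then
$$
|s|=|\nabla u|,\qquad \bar Ds=\tau,\qquad \bar DD-D\bar D=-2iR^N(u_x,u_y).
$$
Set $W=|s|^2+\delta^2$, $a=\langle Ds,s\rangle$ and $b=\langle s,\tau\rangle$. We have $\partial W=a+b$ and
$$
\bar\partial a=|Ds|^2+\langle D\tau,s\rangle+\mathcal R=|Ds|^2+\partial\bar b-|\tau|^2+\mathcal R,
$$
where $\mathcal R=\langle(\bar DD-D\bar D)s,s\rangle$ satisfies $|\mathcal R|\le K_N|s|^4$. Using $\partial\bar b/W=\partial(\bar b/W)+\bar b(a+b)/W^2$, we obtain
$$
\Delta\ell=\bar\partial\Big(\frac{a+b}W\Big)=2\re\bar\partial\Big(\frac bW\Big)+\frac{|Ds|^2-|\tau|^2+\mathcal R}{W}+\frac{|b|^2-|a|^2}{W^2}.
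$$
The first term on the right is $\dv V$ for $V=2\bar b/W$, and $|V|\le2|s||\tau|/W\le|\tau|/\delta$. Since $|a|^2\le|Ds|^2W$, the remaining terms are at least $-q$.
\end{proof}

For $\sigma\ge0$ and $z\in\HH$, let $r_\sigma(z)=\max\{\sigma,y/4\}$, and define the set of good points
$$
\mathcal G_\sigma=\{z\in\Omega:\ \mu(B_{2r_\sigma(z)}(z))\le\eps\}.
$$
The next lemma needs no information about $u$ outside $\mathcal G_\sigma$, apart from the bounds involving $\Lambda$ and $\delta$.

\begin{lemma}\label{good}
For all $a\in\R$, $\rho>0$ and $\sigma\in[0,\rho]$,
\begin{equation}\label{G}
\mu\big(\mathcal G_\sigma\cap B_\rho(a)\big)\le C\rho^2\delta^2+C\rho\int_I\frac{\rho^2}{\rho^2+(x-a)^2}\,f(x)\,dx .
\end{equation}
In particular, by \eqref{rellich},
\begin{equation}\label{G2}
\mu\big(\mathcal G_\sigma\cap B_\rho(a)\big)\le C(\rho\delta+\rho^2\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
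Let $P(z,\xi)=y/(\pi|z-\xi|^2)$ and $G(z,\zeta)=\frac1{2\pi}\log\frac{|z-\bar\zeta|}{|z-\zeta|}$ be the Poisson kernel and the Green function of $\HH$. We use the same letters for the associated integral operators, and extend $q$ by zero. Let $v\in H^1_0(\Omega)\cap C(\overline\Omega)$ solve $\Delta v=\dv V$. Then $\|\nabla v\|_{L^2}\le\|V\|_{L^2}\le\frac12$.

By Lemma \ref{bochner}, the function $\ell-v-Gq-P(\ell\mathbf 1_I)$ is subharmonic in $\Omega$. It tends to $0$ on $(-1,1)$. Its upper limit on $\Gamma$ is at most $\log2$, because $|\nabla u|\le\delta$ there. So it is at most $\log 2$ in $\Omega$. Jensen's inequality gives $\exp P(\ell\mathbf 1_I)\le1+Pf/\delta^2$, and therefore
\begin{equation}\label{pointwise}
|\nabla u|^2\le2\,e^{v}\,e^{Gq}\,(\delta^2+Pf)\qquad\text{in }\Omega .
\end{equation}
Fix $z_0=x_0+iy_0\in\mathcal G_\sigma$, and set $r=r_\sigma(z_0)$ and $B=B_r(z_0)\cap\HH$. Note that $y_0\le4r$. We estimate the three factors in \eqref{pointwise} on $B$.

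Extend $v$ by zero to $\HH$, and then as an odd function of $y$. It has mean zero on $B_{5r}(x_0)\supset B$, so Trudinger's inequality gives $\fint_Be^{6v}\le C$.

For $z\in B$ we have $0\le G(z,\zeta)\le\frac1{2\pi}\log(1+10r/|z-\zeta|)$. As $\int q\le C$, the part of $q$ outside $B_{2r}(z_0)$ contributes at most $C$ to $Gq(z)$. The part inside has mass at most $K_N\eps+\frac14\le1$. By Jensen's inequality, there is a probability measure $\nu$ such that
$$
e^{6Gq(z)}\le C\int\Big(1+\frac{10r}{|z-\zeta|}\Big)^{3/\pi}d\nu(\zeta)\qquad\text{for }z\in B.
$$
Since $3/\pi<2$, it follows that $\fint_Be^{6Gq}\le C$.

Finally, for every $\xi\in\R$,
\begin{equation}\label{kernel}
\Big(\fint_BP(z,\xi)^{3/2}dz\Big)^{2/3}\le\frac{Cr}{r^2+(\xi-x_0)^2}\le C\fint_BP(z,\xi)\,dz .
\end{equation}
For the first inequality, use $P\le1/|z-\xi|$ if $|\xi-x_0|\le2r$, and $P\le Cr/(\xi-x_0)^2$ otherwise. For the second, integrate only over $B\cap\{y\ge r/2\}$.

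We apply H\"older's inequality with exponents $6,6,\frac32$ to \eqref{pointwise}, and then Minkowski's inequality and \eqref{kernel}. This yields
$$
\mu(B)\le C\int_B(\delta^2+Pf).
$$
By Besicovitch's theorem, $\mathcal G_\sigma\cap B_\rho(a)$ is covered by such sets $B$ with bounded overlap, all contained in $B_{2\rho}(a)\cap\HH$. Summing, we get \eqref{G}, because the first inequality in \eqref{kernel} also holds for $B_{2\rho}(a)\cap\HH$.
\end{proof}

\subsubsection{Repulsion by the boundary}

Let $x_1,\dots,x_J\in[-\frac14,\frac14]$, where $1\le J\le2\Lambda/\eps$, and let $0<R\le\frac1{48}$. Set
$$
\varrho(z)=\min_j|z-x_j|,\qquad\omega=\frac R{R+\varrho},\qquad L=\log\frac1R .
$$
Observe that $L\ge 2$, $\|\omega\|_{L^1(\Omega)}\le CR$ and $\|\omega\|_{L^2(\Omega)}^2\le CR^2L$. We first construct a conformal field which is almost vertical near the points $x_j$ and points strictly inward on $I$.

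\begin{lemma}\label{field}
Let $A\ge4$ with $AR\le1$. There is a function $X$, holomorphic in a neighbourhood of $\overline\HH$, such that
\begin{enumerate}[\rm(a)]
\item $|X-i|\le\min\{1,\varrho/(AR)\}$ and $|X|\le CA\omega$ in $\overline\HH$;
\item $\im X\ge\max\{\omega^2/4,\ \omega/(10L)\}$ on $I$, and $\int_I\im X\le CAR$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r>0$, let
$$
b_j(z)=\frac{z-x_j}{z-x_j+ir},\qquad\Pi=\prod_{j=1}^Jb_j,\qquad X_r=i(1-\Pi).
$$
In $\overline\HH$ we have $|z-x_j+ir|^2\ge|z-x_j|^2+r^2$. Hence $|b_j|\le1$, and
$$
|X_r-i|\le\min\{1,\varrho/r\},\qquad|X_r|\le\sum_j|1-b_j|\le\frac{Jr}{\max\{r,\varrho\}}.
$$
On the real axis, $|1-b_j|^2=1-|b_j|^2=r^2/(r^2+(x-x_j)^2)$. Since $\im X_r=\frac12|1-\Pi|^2+\frac12(1-|\Pi|^2)$, we get
$$
\frac12\,\frac{r^2}{r^2+\varrho^2}\le\im X_r\le J^2\frac{r^2}{r^2+\varrho^2}\quad\text{on }\R,\qquad\text{and so}\qquad\int_\R\im X_r\le Cr .
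$$
Put $R'=AR$ and consider the convex combination
$$
X=(1-\beta)X_{R'}+\frac{R'}L\int_{R'}^4X_r\,\frac{dr}{r^2},\qquad\beta=\frac{R'}L\int_{R'}^4\frac{dr}{r^2}\le\frac12 .
$$
As $\int_{R'}^4dr/r\le L$, the above bounds imply (a) and the integral bound in (b). The first term of $X$ gives $\im X\ge\omega^2/4$ on $I$. For $x\in I$, the number $d=\max\{R',\varrho(x)\}$ is at most $2$, and the second term gives
$$
\im X\ge\frac{R'}{2L}\int_d^{2d}\frac{dr}{r^2+\varrho^2}\ge\frac{R'}{10Ld}\ge\frac\omega{10L}.\qedhere
$$
\end{proof}

\begin{prop}\label{repulsion}
There is $R_0=R_0(N,\Lambda)\in(0,\frac1{48}]$ with the following property. Let $R\le R_0$, and let $S\subset\Omega\cap\{\varrho\le11R\}$ be a Borel set such that $\Omega\setminus S\subset\mathcal G_R$. Set
$$
Q=\Big(\int_{\Omega\setminus S}\omega^2|\nabla u|^2\Big)^{1/2}.
$$
Let $K\ge1$, and let $Y$ be a vector field with $|Y|\le K\omega$ in $\Omega$ and $Y=i$ on $S$. Then
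$$
-\int_\Omega\tau\cdot\partial_Yu\ \ge\ K\delta Q-C_KRL\delta^2,
$$
where $C_K$ depends only on $N$, $\Lambda$ and $K$.
\end{prop}

\begin{proof}
Take $X$ from Lemma \ref{field}, with $A$ to be fixed in Step 1. Let
$$
\eta=\min\{1,(12-\varrho/R)_+\},\qquad Z=X+\eta(i-X),\qquad\mathcal B=\int_IZ_2f\,dx .
$$
Then $Z=i$ on $S$. Moreover, $\bar\partial Z$ vanishes a.e. outside the set $\mathcal U=\Omega\cap\{11R<\varrho<12R\}$, which is disjoint from $S$, and $|\bar\partial Z|\le12/(AR)$ on $\mathcal U$. Since $0\le\im X\le2$, we have $Z_2\ge\frac12\im X$. Thus
\begin{equation}\label{gain}
\int_I\omega^2f\le8\mathcal B,\qquad\int_I\omega f\le20L\,\mathcal B .
\end{equation}

\emph{Step 1: the nonconformal part of $Z$.} We apply \eqref{G} to the balls $B_{12R}(x_j)$ and use \eqref{gain}. This gives
$$
\frac12\int_\Omega|\bar\partial Z|\,|\nabla u|^2\le\frac{6}{AR}\,\mu(\mathcal U)\le\frac{C_0}A\,(R\delta^2+\mathcal B),
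$$
with $C_0$ independent of $A$. Fix $A=\max\{4,4C_0\}$ and $R_0=\min\{1/A,1/48\}$. From now on,
$$
|Z|\le C\omega\ \text{ in }\Omega,\qquad|Z|\le CR\ \text{ on }\Gamma,\qquad\int_IZ_2\le CR .
$$

\emph{Step 2: the tangential part of $Z$.} The function $w=(u-\varphi(x))\cdot\varphi'(x)$ satisfies $w=0$ and $w_y=\varphi'\cdot u_y$ on $I$. Since $|\Delta u|\le|\tau|+C|\nabla u|^2$, we have
$$
|\nabla w|\le C(1+|\nabla u|),\qquad|\Delta w|\le C(1+|\tau|+|\nabla u|^2).
$$
The vector field $(Z_1w_x+Z_2w_y,\ Z_1w_y-Z_2w_x)$ has divergence $Z_1\Delta w+w_x\re\bar\partial Z+w_y\im\bar\partial Z$. Its outer normal component on $I$ is $-Z_1w_y$. As $Z_1=0$ on $S$, the divergence theorem and the Cauchy--Schwarz inequality give
\begin{align*}
\Big|\int_IZ_1\,\varphi'\cdot u_y\Big|&\le C\int_{\Omega\setminus S}\omega\,(1+|\tau|+|\nabla u|^2)+\frac CR\int_{\mathcal U}(1+|\nabla u|)+CR\\
&\le C\big(R\sqrt L\,\delta+Q\big).
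\end{align*}

\emph{Step 3: an estimate for $Q$.} Choose the integer $k_0\le CL$ such that $2\le2^{k_0}R<4$. In $\Omega$,
$$
\omega^2\le C\sum_{j}\sum_{k=0}^{k_0}4^{-k}\mathbf 1_{B_{2^kR}(x_j)}.
$$
We apply \eqref{G} to each of these balls. Since $\sum_{k\ge0}2^kR/(4^kR^2+\xi^2)\le C/(R+|\xi|)$ for all $\xi\in\R$, we obtain from \eqref{gain} that
\begin{equation}\label{Q}
Q^2\le CR^2L\delta^2+CR\int_I\omega f\le CRL\,(R\delta^2+\mathcal B).
\end{equation}

\emph{Step 4: conclusion.} Insert Steps 1 and 2 into \eqref{P}, and recall that $\delta\ge1$. We find
$$
-\int_\Omega\tau\cdot\partial_Zu\ge\tfrac14\mathcal B-CQ-CRL\delta^2 .
$$
The field $Y-Z$ vanishes on $S$ and is bounded by $CK\omega$. Hence $|\int_\Omega\tau\cdot\partial_{Y-Z}u|\le CK\delta Q$, and
$$
-\int_\Omega\tau\cdot\partial_Yu-K\delta Q\ge\tfrac14\mathcal B-CK\delta Q-CRL\delta^2 .
$$
By \eqref{Q} and Young's inequality, $CK\delta Q\le\frac14(R\delta^2+\mathcal B)+C_KRL\delta^2$. The proposition follows.
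\end{proof}

\subsection{Estimates along the flow}

Let $\Psi$ be a Lipschitz function on $\overline\Omega$ which vanishes near $\Gamma$. Since $u_t=0$ on $I$, equation \eqref{flow} and an integration by parts give
\begin{equation}\label{energy}
\int_\Omega\Psi\,\partial_t|\nabla u|^2=-2\int_\Omega\lambda^{-1}\big(\Psi|\tau|^2+\tau\cdot\partial_{\nabla\Psi}u\big).
\end{equation}
Consequently,
\begin{equation}\label{crude}
\Big|\int_\Omega\Psi\,\partial_t|\nabla u|^2\Big|\le C\big(\delta^2\sup|\Psi|+\delta\sup|\nabla\Psi|\big).
\end{equation}

\subsubsection{The height of concentration}

Define
$$
h(t)=\sup\big\{y>0:\ \mu_t\big(B_{y/2}(x+iy)\big)\ge\eps\ \text{ for some }x\in\R\big\},
$$
with $h(t)=0$ if this set is empty. The mass $\mu_t(B_{y/2}(z))$ is continuous in $(z,t)\in\HH\times[0,T)$ and vanishes for large $|z|$. So the supremum is attained when it is positive, and $h$ is upper semicontinuous on $[0,T)$. By \eqref{outside}, $h(t)\to0$ as $t\to T$. At time $t$, every point of $\Omega$ with $y>h(t)$ belongs to $\mathcal G_0$.

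\begin{lemma}\label{hzero}
If $h(t)=0$ for all $t$ close to $T$, then \eqref{noconc} holds.
\end{lemma}

\begin{proof}
By \eqref{delta}, there are times $t_k\to T$ such that $\rho_k\delta(t_k)\to0$, where $\rho_k=\sqrt{T-t_k}$. At these times $\mathcal G_0=\Omega$, so \eqref{G2} gives $\mu_{t_k}(B_{2\rho_k})\to0$. Apply \eqref{crude} to a cut-off function which equals $1$ on $B_{\rho_k}$, is supported in $B_{2\rho_k}$ and has gradient at most $C/\rho_k$. Integrating in time, we get
$$
\sup_{t_k\le t<T}\mu_t(B_{\rho_k})\le\mu_{t_k}(B_{2\rho_k})+C\int_{t_k}^T\delta^2+C\Big(\int_{t_k}^T\delta^2\Big)^{1/2}\longrightarrow0 .\qedhere
$$
\end{proof}

\subsubsection{An almost monotonicity formula}

We weight the energy by the height $y$, keeping only the part which lies near points of concentration. Fix smooth functions $\chi$, $\Theta$, $\psi_0$ with values in $[0,1]$ such that
\begin{itemize}
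\item $\chi=1$ on $B_2$ and $\chi$ is supported in $B_3$;
\item $\Theta=0$ on $(-\infty,\eps/2]$ and $\Theta=1$ on $[\eps,\infty)$;
\item $\psi_0=1$ on $[0,4]$ and $\psi_0=0$ on $[5,\infty)$.
\end{itemize}
For $R>0$, let $\psi(y)=y\,\psi_0(y/R)$ and
$$
m(z,t)=\int\chi\Big(\frac{z-\zeta}R\Big)d\mu_t(\zeta),\qquad M_R(t)=\int\lambda(z)\,\psi(y)\,\Theta(m(z,t))\,d\mu_t(z).
$$
The function $M_R$ is smooth on $[0,T)$. By \eqref{outside}, there is $t_0<T$ such that $\mu_t(\Omega\setminus B_{1/8})<\eps/2$ for $t\ge t_0$.

\begin{prop}\label{mono}
For $0<R\le R_0$ and $t_0\le t<T$:
\begin{enumerate}[\rm(i)]
\item $M_R(t)\le\Lambda^2h(t)+CR\,(R\delta+R^2\delta^2)$;
\item $|M_R'(t)|\le C(R\delta^2+\delta)$;
\item if $h(t)\le R$, then $M_R'(t)\ge-CR\log(1/R)\,\delta^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $t$. The functions $\psi\Theta(m)$ and $\psi\Theta'(m)$ are supported in
$$
\mathcal K=\{z\in\overline\HH:\ y\le5R,\ m(z,t)\ge\eps/2\}\subset B_{1/8+3R}.
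$$
If $\mathcal K$ is empty, then $M_R(t)=M_R'(t)=0$. Otherwise, choose a maximal set of points $z_1,\dots,z_J\in\mathcal K$ at mutual distance at least $6R$. The balls $B_{3R}(z_j)$ are disjoint and have mass at least $\eps/2$, so $J\le2\Lambda/\eps$. With $x_j=\re z_j$ and the notation of Lemma \ref{field}, we have $|x_j|\le\frac14$ and $\mathcal K\subset\{\varrho<11R\}$.

The region $y\le h(t)$ contributes at most $\Lambda^2h(t)$ to $M_R(t)$. The rest of $\mathcal K\cap\Omega$ lies in $\mathcal G_0$, so \eqref{G2} on the balls $B_{11R}(x_j)$ proves (i).

By the chain rule and Fubini's theorem, $M_R'(t)=\int_\Omega\Psi\,\partial_t|\nabla u|^2$, where
$$
\Psi=\lambda\psi\Theta(m)+\Psi_1,\qquad\Psi_1(\zeta)=\int\lambda(z)\,\psi(y)\,\Theta'(m(z,t))\,\chi\Big(\frac{z-\zeta}R\Big)d\mu_t(z).
$$
This function vanishes near $\Gamma$. As $|\nabla m|\le C/R$, it satisfies $|\Psi|\le CR$ and $|\nabla\Psi|\le C$. So (ii) follows from \eqref{crude}.

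Assume now that $h(t)\le R$, and let
$$
S=\{z\in\Omega:\ y\le4R,\ m(z,t)>\eps\}\subset\mathcal K .
$$
We claim that $\Omega\setminus S\subset\mathcal G_R$. Let $z\in\Omega\setminus S$. If $y>4R$, then $\mu_t(B_{y/2}(z))<\eps$ because $y>h(t)$. If $y\le4R$, then $\mu_t(B_{2R}(z))\le m(z,t)\le\eps$. This proves the claim.

Write $\lambda^{-1}\nabla\Psi=Y+Y_1$, where $Y=\nabla(\psi\Theta(m))$. Then $Y=i$ on $S$. Also $|Y|\le C\omega$, since $Y$ is bounded and supported in $\mathcal K$, where $\omega\ge\frac1{12}$. Let $Q$ be as in Proposition \ref{repulsion}. Because $\Theta'(m)=0$ on $S$,
$$
|Y_1|\le CR+C|\nabla\Psi_1|\le CR+C\mu_t(\mathcal K\setminus S)\le CR+C\min\{\Lambda,144Q^2\}\le C(R+Q).
$$
Thus \eqref{energy} gives
$$
M_R'(t)\ge-CR\delta^2-C\delta Q-2\int_\Omega\tau\cdot\partial_Yu .
$$
Proposition \ref{repulsion}, with $K=K(N,\Lambda)$ large enough, now yields (iii).
\end{proof}

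\subsubsection{End of the proof}

Set $c_1=\eps/(2\Lambda)$ and $\theta=c_1/(4\Lambda^2)\in(0,1)$. The following lemma gives a lower bound for the cost of lowering $h$ by the factor $\theta$.

\begin{lemma}\label{cost}
There is $t_*<T$ such that, if $t_1\in[t_*,T)$, $R=h(t_1)>0$ and $h\le R$ on $[t_1,T)$, then $R\le R_0$ and
$$
\int_{\{t\in(t_1,T):\ h(t)\ge\theta R\}}\delta^2\,dt\ge\frac c{\log(1/R)} .
$$
\end{lemma}

\begin{proof}
Since $h(t)\to0$, we may choose $t_*\ge t_0$ so close to $T$ that necessarily
$$
R\le R_0\qquad\text{and}\qquad5\Lambda\int_{\Omega\cap\{y\le5R\}}|\nabla u_T|^2\le\frac{c_1}4 .
$$
There is a point $z_0$ with $\im z_0=R$ and $\mu_{t_1}(B_{R/2}(z_0))\ge\eps$. On this ball, $m(\cdot,t_1)\ge\eps$ and $\psi\ge R/2$. Hence $M_R(t_1)\ge c_1R$.

On the other hand, $\psi\le\sigma$ on $B_\sigma$, and $u(t)\to u_T$ in $C^1(\overline\Omega\setminus B_\sigma)$, for every $\sigma>0$. It follows that
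$$
\limsup_{t\to T}M_R(t)\le\Lambda\int_\Omega\psi\,|\nabla u_T|^2\le\frac{c_1R}4 .
$$
So there is a first time $t_2\in(t_1,T)$ at which $M_R=c_1R/2$.

Let $t\in[t_1,t_2]$ be such that $h(t)<\theta R$. Since $M_R(t)\ge c_1R/2$, Proposition \ref{mono}(i) forces $R\delta(t)\ge c$. By Proposition \ref{mono}(ii), we then have $M_R'(t)\ge-C_1R\delta^2$ with $C_1=C_1(N,\Lambda)$. At all other times in $[t_1,t_2]$ we use Proposition \ref{mono}(iii). Altogether,
$$
\frac{c_1R}2\le M_R(t_1)-M_R(t_2)\le C_1R\int_{t_*}^T\delta^2\,dt+CR\log\frac1R\int_{\{t\in(t_1,t_2):\ h(t)\ge\theta R\}}\delta^2\,dt .
$$
It remains to increase $t_*$ so that $C_1\int_{t_*}^T\delta^2\le c_1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{hzero}, it is enough to show that $h=0$ on $[t_*,T)$. Suppose that $h(t')>0$ for some $t'\in[t_*,T)$. For each integer $k\ge1$ with $\theta^k\le h(t')$, let
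$$
t_k=\sup\{t\in[t',T):\ h(t)\ge\theta^k\}.
$$
Since $h(t)\to0$, we have $t_k<T$. By upper semicontinuity, $R_k=h(t_k)\ge\theta^k$, while $h<\theta^k$ on $(t_k,T)$. So Lemma \ref{cost} applies at time $t_k$. The set of times which appears there is contained in $\{\theta^{k+1}\le h<\theta^k\}$. Therefore
$$
\int_{\{\theta^{k+1}\le h<\theta^k\}}\delta^2\,dt\ge\frac c{\log(1/R_k)}\ge\frac c{k\log(1/\theta)} .
$$
These sets are disjoint. Summing over $k$ gives $\int_0^T\delta^2\,dt=\infty$, which contradicts \eqref{delta}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

We use the following results of Struwe \cite{Str} and Chang \cite{Chang}; see also \cite{CL,LW}.
\begin{enumerate}[\rm(A)]
\item Let $u$ be a smooth solution of \eqref{HMF} on $\Sigma\times[0,T)$, with $T<\infty$. There are $\eps_*>0$ and a finite set $\mathcal S\subset\Sigma$ such that $u$ extends smoothly to $(\Sigma\setminus\mathcal S)\times[0,T]$, and
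\begin{equation}\label{conc}
\limsup_{t\to T}\int_{B_r(p)}|\nabla u(t)|_g^2\,dv_g\ge\eps_*\qquad\text{for all }p\in\mathcal S\text{ and }r>0 .
\end{equation}
\item For a smooth initial datum with boundary values $\varphi$, the flow can be continued for all time by restarting it from the weak limit at each singular time. The resulting Struwe--Chang solution is smooth on $\Sigma\times(0,\infty)$ except at finitely many points $(p_j,T_j)$. At each of them, \eqref{conc} holds with $p=p_j$ and $t\uparrow T_j$.
\end{enumerate}

\subsection{Proof of Theorem \ref{main}}
By (A), we only have to show that $\mathcal S\cap\partial\Sigma=\emptyset$. Suppose that $p\in\mathcal S\cap\partial\Sigma$. Choose isothermal coordinates, smooth up to the boundary, which map a closed neighbourhood of $p$ onto $\overline\Omega$, its intersection with $\partial\Sigma$ onto $I$, and $p$ to $0$. We take this neighbourhood so small that it contains no other point of $\mathcal S$.

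In these coordinates $g=\lambda|dz|^2$, and \eqref{HMF} becomes \eqref{flow}. The energy identity
$$
\frac d{dt}\int_\Sigma|\nabla u|_g^2\,dv_g=-2\int_\Sigma|u_t|^2\,dv_g
$$
provides the two integral bounds in Theorem \ref{local}, and (A) provides the convergence away from $0$. Hence \eqref{noconc} holds. As the energy is conformally invariant, this contradicts \eqref{conc}.\hfill\qed

\subsection{Proof of Corollary \ref{cor}}
Let $(p_j,T_j)$ be the singular points in (B). For small $\sigma>0$, the solution is smooth on $\Sigma\times[T_j-\sigma,T_j)$. By Theorem \ref{main}, its gradient stays bounded near $\partial\Sigma$ during this time interval. So \eqref{conc} shows that $p_j\notin\partial\Sigma$. We may therefore take for $U$ the complement in $\Sigma$ of the finitely many points $p_j$.\hfill\qed

\end{document}
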